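\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\htt}{\operatorname{ht}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\pr}{\mathbb P}

\begin{document}

\title[Montgomery's conjecture for a family of $L$-functions]{The true order of the error term in the prime number theorem for a family of $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Montgomery conjectured that the error term in the prime number theorem has maximal order $\frac1{2\pi}\sqrt x(\log\log\log x)^2$. Lamzouri derived the lower bound from an effective linear independence hypothesis, while the best upper bound under the Riemann hypothesis is still von Koch's. We prove both halves of the conjecture, with the predicted constant, for almost every member of a family of non-automorphic $L$-functions in the Selberg class. We also find the exact maximal order of the summatory function of their M\"obius function. The only non-classical input is the recently announced zero-free half-plane for $\zeta(s)$.
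\end{abstract}

\maketitle

\section{Introduction}

Under the Riemann hypothesis RH, the normalised error terms of prime number theory are trigonometric series in $\log x$, whose frequencies are the ordinates of the zeros of an $L$-function. Since the work of Wintner \cite{Wi} and Ingham \cite{In}, it has been customary to assume that these ordinates are linearly independent over $\mathbb Q$, so that the terms behave like independent random variables. This model led Montgomery \cite{Mo} to conjecture that
\begin{equation}\label{Mont}
\limsup_{x\to\infty}\frac{\pm(\psi(x)-x)}{\sqrt x(\log\log\log x)^2}=\frac1{2\pi}
\end{equation}
for both signs. Ng \cite{Ng} extended this prediction to general error terms.

What is known lies far from \eqref{Mont} on both sides. The orders of magnitude in Littlewood's estimate $\Omega_\pm(\sqrt x\log\log\log x)$, and in von Koch's estimate $O(\sqrt x(\log x)^2)$ under RH, have never been improved. Lamzouri \cite{La} obtained the inequality $\geq$ in \eqref{Mont} from his Effective Linear Independence conjecture ELI. This asserts that a non-trivial linear form in the $N(T)$ positive ordinates up to $T$, with integer coefficients of size at most $N(T)$, is $\gg_\ep\exp(-T^{1+\ep})$ in absolute value. The opposite inequality is of a different nature. It asks for cancellation, at every single $x$, among the zeros of height between $\log\log x$ and $\sqrt x$, and ELI gives no useful information about these. Improvements of von Koch's bound have relied on forms of the pair correlation conjecture (see \cite{HB} and \cite{GoSu}).

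To our knowledge, the analogue of \eqref{Mont} has not been established for any function of positive degree in the Selberg class. In this paper we establish it for uncountably many.

Put $\Gamma_{\mathbb R}(s)=\pi^{-s/2}\Gamma(s/2)$. For positive integers $d$ and $q$, let $\cF(d,q)$ be the set of Euler products
$$F(s)=\prod_p\prod_{j=1}^d\big(1-\alpha_j(p)p^{-s}\big)^{-1},\qquad|\alpha_j(p)|=1,$$
with real Dirichlet coefficients, such that $q^{s/2}\Gamma_{\mathbb R}(s)^dF(s)$ extends to an entire function of order one which is invariant under $s\mapsto1-s$. These functions belong to the Selberg class. We write $\psi_F(x)$ and $M_F(x)$ for the sums over $n\leq x$ of the coefficients of $-F'/F$ and $1/F$. Since $F$ has no pole, $\psi_F(x)$ is itself the error term in the prime number theorem for $F$.

Let $\ep_0>0$ be a small absolute constant, and let $\cC$ be the set of real sequences $c=(c_p)$, indexed by the primes, with $|c_p|\leq\ep_0p^{-2}$. We make $\cC$ a probability space by putting
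\begin{equation}\label{Measure}
c_p=\ep_0p^{-2}\sum_{j\geq1}2^{-j}\xi_{p,j},
\end{equation}
where the $\xi_{p,j}$ are independent and uniform on $[-1,1]$. \emph{Throughout, $d$ is any integer exceeding a suitable absolute constant, and $q$ is any integer that is large enough in terms of $d$.} In Proposition \ref{ProConstr} we attach to each $c\in\cC$ a function $F_c\in\cF(d,q)$, all of whose non-trivial zeros are simple and lie on the critical line.

\subsection{The error term in the prime number theorem}

A function of degree $d$ has asymptotically $d$ times as many zeros as $\zeta(s)$, so the constant predicted by Montgomery's heuristic is $d/(2\pi)$. Our main result confirms this.

\begin{thm}\label{ThmPsi}
For almost all $c\in\cC$, and for both signs, the function $F=F_c$ satisfies
$$\limsup_{x\to\infty}\frac{\pm\psi_F(x)}{\sqrt x(\log\log\log x)^2}=\frac d{2\pi}.$$
More precisely, as $X\to\infty$ we have
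$$\max_{2\leq x\leq X}\frac{\pm\psi_F(x)}{\sqrt x}\sim\frac d{2\pi}(\log\log\log X)^2.$$
\end{thm}

\subsection{The summatory function of the M\"obius function}

Even less is known about the classical sum $M(x)$. It has not been shown that $M(x)/\sqrt x$ is unbounded, while under RH Soundararajan \cite{So} bounded it by $\exp((\log x)^{1/2+\ep})$. Gonek and Ng conjectured that its maximal order is a constant times $(\log\log\log x)^{5/4}$ (see \cite{Ng}).

\begin{thm}\label{ThmM}
For almost all $c\in\cC$, and for both signs, the function $F=F_c$ satisfies
$$\max_{2\leq x\leq X}\frac{\pm M_F(x)}{\sqrt x}\sim B_F\log\log\log X$$
as $X\to\infty$, where
$$B_F=\frac1\pi\prod_p\int_0^1\prod_{j=1}^d\left|1-\frac{\alpha_j(p)e^{2\pi i\theta}}{\sqrt p}\right|d\theta\in(0,\infty).$$
\end{thm}

This is exactly what Ng's general conjecture predicts for $F$. The exponent $5/4$ for $\zeta(s)$ comes from the expected order $T(\log T)^{1/4}$ of $\sum_{0<\gamma\leq T}|\zeta'(\rho)|^{-1}$, whereas the corresponding sum for $F$ is asymptotic to $B_FT/2$.

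\subsection{Linear forms in the zeros}

Let $\gamma_1<\gamma_2<\cdots$ be the positive ordinates of $F_c$. The lower bounds in these theorems rest on the following estimate of Lang--Waldschmidt type. For a finitely supported sequence of integers $\ell=(\ell_n)$, put $\htt(\ell)=\prod_{\ell_n\neq0}2n|\ell_n|$.

\begin{thm}\label{ThmELI}
There is a constant $C=C(d,q)$ such that, for almost all $c\in\cC$,
$$\Big|\sum_n\ell_n\gamma_n\Big|\gg_c\htt(\ell)^{-C}\qquad\text{for all }\ell\neq0.$$
\end{thm}

For the forms that occur in ELI this gives the lower bound $\exp(-O(T(\log T)^2))$, which is the order suggested by the heuristic in \cite{La}. Thus Theorem \ref{ThmPsi} also shows that the lower bound which Lamzouri and Ng deduce from ELI is best possible in the Selberg class. The proof of Theorem \ref{ThmELI} shows that the law of $\gamma_1$ has no atoms, so our results apply to uncountably many distinct functions.

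\begin{rem}
We do not prove \eqref{Mont} itself. The coefficients $a_p$ of our functions satisfy $\sum_pa_p^2/p<\infty$, so the $F_c$ are not automorphic and do not obey Selberg's orthonormality relation. Moreover, their zeros are locally almost equally spaced.
\end{rem}

\begin{rem}
We use one non-classical result, namely that
\begin{equation}\label{QRH}
\zeta(s)\neq0\quad\text{for }\re s>7/8.
\end{equation}
This is part of Theorem 1.1 of the OpenAI preprint \cite{Op}. A reader who prefers may regard \eqref{QRH}, which is weaker than RH, as our sole hypothesis.
\end{rem}

Several of our tools come from earlier work. Euler products with a prescribed continuation were constructed by discretising a Mellin integral on the primes by Seip \cite{Se} and by Bochkov and Romanov \cite{BoRo}. Sums of the shape \eqref{Shape} below, whose zeros are located by a monotonic phase, were studied by Gonek \cite{Go}. The freedom available in large degree is akin to the Fourier non-uniqueness of Kulikov, Nazarov and Sodin \cite{KNS}. The use of curvature in Section \ref{SecELI} is familiar from Diophantine approximation on manifolds \cite{KlMa}.

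\section{Key ingredients and outline of the proof of Theorems \ref{ThmPsi} and \ref{ThmM}}

After $\ep_0$ we choose, in this order, a small absolute constant $\omega$, a much smaller absolute constant $\eta$, the degree $d$ and the conductor $q$. We put $\kappa=40\eta$. Implied constants may depend on $\eta$. They may also depend on $d$ and $q$, except in Sections \ref{SubPrimes}--\ref{SubFixed} and in the proof of Lemma \ref{LemCurv}. They do not depend on $c$ unless this is indicated. We write $s=\sigma+i\tau$ and
$$\cL(s)=\log(|\tau|+3),\qquad\chi(s)=q^{1/2-s}\left(\frac{\Gamma_{\mathbb R}(1-s)}{\Gamma_{\mathbb R}(s)}\right)^d,\qquad\chi(\tfrac12+i\tau)=e^{-2i\phi_0(\tau)},$$
where $\phi_0$ is continuous and $\phi_0(0)=0$.

\begin{pro}\label{ProConstr}
For each $c\in\cC$, the construction of Section \ref{SecConstr} gives real numbers $a_p$ with $|a_p|\leq p^{-1/2+\eta}$ such that
\begin{equation}\label{Euler}
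F(s)=F_c(s)=\prod_p\big(1-a_pp^{-s}-a_pp^{-(d-1)s}+p^{-ds}\big)^{-1}
\end{equation}
belongs to $\cF(d,q)$. In the strip $|\sigma-1/2|<\eta$ we have
\begin{equation}\label{Shape}
F(s)=e^{G(s)}+\chi(s)e^{G(1-s)},
\end{equation}
where $G=G_c$ is holomorphic and $G(s)\ll\cL(s)^\kappa$. The function $\phi(\tau)=\phi_0(\tau)+\im G(1/2+i\tau)$ is odd and increasing. The non-trivial zeros of $F$ are the points $\rho_n=1/2+i\gamma_n$ and their conjugates, where $\phi(\gamma_n)=\pi(n-1/2)$ for $n\geq1$. Moreover $F'(\rho_n)=2\phi'(\gamma_n)e^{G(\rho_n)}\neq0$.
\end{pro}

In particular $\phi'(\tau)\sim\frac d2\log\tau$ and $\gamma_n\sim2\pi n/(d\log n)$. We treat the two theorems together, by letting either
$$E(t)=e^{-t/2}\psi_F(e^t),\quad r_n=-\frac1{\rho_n},\quad A=2,\quad\beta=\frac d{2\pi},$$
or
$$E(t)=e^{-t/2}M_F(e^t),\quad r_n=\frac1{\rho_nF'(\rho_n)},\quad A=1,\quad\beta=B_F.$$
In these two cases we have, respectively,
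\begin{equation}\label{Amp}
r_n=\frac{\cA(\gamma_n)}{\rho_n\phi'(\gamma_n)},\quad\text{where }\ \cA(\tau)=-\phi'(\tau)\ \text{ or }\ \cA(\tau)=\tfrac12e^{-G(1/2+i\tau)}.
\end{equation}

\begin{lem}\label{LemBasic}
For every $c\in\cC$ we have, as $N\to\infty$,
\begin{equation}\label{Sums}
\cH(N):=2\sum_{n\leq N}|r_n|\sim\beta(\log N)^A,\qquad\sum_{N<n\leq2N}|r_n|^2\ll\frac{(\log N)^2}N.
\end{equation}
If $t$ is large and $N$ is an integer with $e^{2t}\leq N<2e^{2t}$, then
\begin{equation}\label{Explicit}
E(t)=2\re\sum_{n\leq N}r_ne^{i\gamma_nt}+O(1).
\end{equation}
\end{lem}

The heart of the proof is to show that the large zeros never conspire. Define
$$S_N(t)=\sum_{N<n\leq2N}r_ne^{i\gamma_nt}.$$
When $t$ is not much larger than $\log N$, cancellation comes from the curvature of $\phi_0$.

\begin{pro}\label{ProSmall}
For every $c\in\cC$ and every large $N$ we have $S_N(t)\ll(\log N)^{-2}$, uniformly for $\frac13\log N\leq t\leq(\log N)^{3/2}$.
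\end{pro}

For larger $t$ it comes from the randomness of the $c_p$, which move distant zeros almost independently.

\begin{pro}\label{ProLarge}
Let $0<\ep<1/2$. For almost all $c\in\cC$ we have $S_N(t)\ll_{c,\ep}(\log N)^{-2}$ for all large powers of two $N$, uniformly for $(\log N)^{3/2}\leq t\leq\exp(N^{1-\ep})$.
\end{pro}

We now deduce the two theorems from these results and Theorem \ref{ThmELI}.

\begin{proof}[Proof of Theorems \ref{ThmPsi} and \ref{ThmM}]
Fix $c$ for which Theorem \ref{ThmELI} holds and Proposition \ref{ProLarge} holds for every rational $\ep$. Let $\ep$ be small and rational, let $t$ be large, and let $N_0$ be the least power of two with $N_0^{1-\ep}\geq\log t$. We use \eqref{Explicit} with $N$ a power of two, and split the terms with $n>N_0$ into dyadic ranges. Each range is covered by one of the two propositions, and $\sum_jj^{-2}<\infty$. Hence
\begin{equation}\label{Short}
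E(t)=2\re\sum_{n\leq N_0}r_ne^{i\gamma_nt}+O_{c,\ep}(1)
\end{equation}
for \emph{all} large $t$. By \eqref{Sums} this gives $|E(t)|\leq(\beta+O(\ep))(\log\log t)^A$, which proves the upper bounds.

For the lower bounds we use the product of Fej\'er kernels of Bohr and Jessen \cite{BoJe}. Let $X$ be large, $m=\lfloor(\log X)^{1-\ep}\rfloor$ and $\theta_n=\arg(\pm r_n)$, and put
$$\mathcal R(t)=\prod_{n\leq m}\ \sum_{|l|<m}\Big(1-\frac{|l|}m\Big)e^{il(\gamma_nt+\theta_n)}\geq0.$$
When we expand $\mathcal R(t)$ or $\mathcal R(t)\cos(\gamma_nt+\theta_n)$, with $n\leq m$, we get $O((2m)^m)$ terms. By Theorem \ref{ThmELI}, each non-trivial linear form among their frequencies is $\gg_c(2m^2)^{-Cm}$ in absolute value. Since $m^m=X^{o(1)}$, the mean values of these two functions on $[X/2,X]$ are $1+o(1)$ and $1-1/m+o(1)$, uniformly in $n$. Hence some $t\in[X/2,X]$ satisfies
$$\pm2\re\sum_{n\leq m}r_ne^{i\gamma_nt}\geq(1+o(1))\cH(m).$$
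For this $t$, \eqref{Short} and \eqref{Sums} give
$$\pm E(t)\geq(2+o(1))\cH(m)-\cH(N_0)\geq(\beta-O(\ep))(\log\log X)^A.$$
Replacing $X$ by $\log X$ and letting $\ep\to0$ completes the proof.
\end{proof}

\section{The construction: Proofs of Proposition \ref{ProConstr} and Lemma \ref{LemBasic}}\label{SecConstr}

Any function of the shape \eqref{Shape} satisfies the functional equation. We shall find $G$ by a fixed point argument, so that it also has an Euler product.

\subsection{Sums over primes}\label{SubPrimes}
Let $P(z)=\sum_p(\log p)p^{-z}$.

\begin{lem}\label{LemP}
The function $P(z)-1/(z-1)$ is holomorphic for $\re z>7/8$. It is $O(\cL(z))$ for $8/9\leq\re z\leq2$, and $O(\cL(z)^\kappa)$ for $|\re z-1|\leq4\eta$. Moreover, if $Y\geq1$, $z\neq1$ and $|\re z-1|\leq1/100$, then
\begin{equation}\label{Approx}
P(z)=\sum_p\frac{\log p}{p^z}e^{-p/Y}-\Gamma(1-z)Y^{1-z}+O\big(Y^{-1/10}\cL(z)\big).
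\end{equation}
\end{lem}

\begin{proof}
The Dirichlet series of $P+\zeta'/\zeta$ converges absolutely for $\re z>1/2$. So the continuation and the first bound follow from \eqref{QRH} and the partial fraction formula for $\zeta'/\zeta$ \cite[Lemma 12.1]{MoVa}. The sum in \eqref{Approx} equals $\frac1{2\pi i}\int_{(1/2)}P(z+w)\Gamma(w)Y^wdw$, and moving the line to $\re w=-1/10$ proves \eqref{Approx}. The second bound is trivial for $|\im z|\leq1$, and otherwise follows on taking $Y=\cL(z)^{10}$.
\end{proof}

\subsection{The zeros}
Let $\alpha\in\{\eta,2\eta\}$; we take $\alpha=\eta$ unless we say otherwise. Let $\cB$ be the Banach space of functions $G$ which are continuous on the strip $|\sigma-1/2|\leq\alpha$ and holomorphic inside it, with finite norm $\|G\|=\sup|G(s)|/\cL(s)$. We also put $\|G\|_0=\sup|G(s)|(1+|\tau|)^{-10}$, so that $\|G\|_0\leq2\|G\|$. Define
$$\Theta_G(s)=\chi(s)e^{G(1-s)-G(s)},\qquad\phi_G(u)=\phi_0(u)+\frac{G(\frac12+iu)-G(\frac12-iu)}{2i},$$
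where $u$ may be complex. Then $\Theta_G(s)\Theta_G(1-s)=1$ and $\Theta_G(\frac12+iu)=e^{-2i\phi_G(u)}$.

Put $\lambda(s)=\log q+d\cL(s)$. Stirling's formula gives
\begin{equation}\label{Stirling}
-\frac{\chi'}\chi(s)=\lambda(s)+O(d),\qquad\log|\chi(s)|=-(\sigma-\tfrac12)\big(\lambda(s)+O(d)\big)
\end{equation}
for $|\sigma-1/2|\leq1/4$. Let $\|G\|\leq1$ and $s=\frac12+iu$ with $|\sigma-1/2|\leq3\eta/4$. Then $G'(s)\ll\cL(s)$ by Cauchy's estimate, and therefore, since $d$ and $q$ are large,
\begin{equation}\label{Phase}
2\phi_G'(u)=-\frac{\Theta_G'}{\Theta_G}(s)=\lambda(s)(1+\theta),\qquad|\theta|\leq\frac1{10}.
\end{equation}
Let $g_n>0$ be defined by $\phi_0(g_n)=\pi(n-1/2)$.

\begin{lem}\label{LemZeros}
Let $\|G\|<1$. The zeros of $1+\Theta_G$ in $|\sigma-1/2|<3\eta/4$ are simple. They are the points $1/2\pm i\gamma_n(G)$ with $n\geq1$, where $\phi_G(\gamma_n(G))=\pi(n-1/2)$. Each $\gamma_n(G)$ is holomorphic in $G$, and
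\begin{equation}\label{Gram}
|\gamma_n(G)-g_n|\leq\frac{3|\phi_G(g_n)-\phi_0(g_n)|}{\lambda(\frac12+ig_n)}\leq\frac3d.
\end{equation}
If $G$ is real on the real axis, then every $\gamma_n(G)$ is real.
\end{lem}

\begin{proof}
By \eqref{Phase} we have $\re\phi_G'>0$ on the convex region $|\im u|<3\eta/4$, so the odd function $\phi_G$ is injective there. On the disc $|u-g_n|\leq\eta/2$ we have
$$\phi_G(u)-\phi_G(g_n)=\tfrac12\lambda(\tfrac12+ig_n)(u-g_n)(1+\theta),\qquad|\theta|\leq1/5,$$
while $|\phi_G(g_n)-\phi_0(g_n)|\leq\lambda(\frac12+ig_n)/d$. Rouch\'e's theorem gives a solution $\gamma_n(G)$ in this disc, and \eqref{Gram} follows. Holomorphy follows from the implicit function theorem, and the last assertion from uniqueness.
\end{proof}

\subsection{The fixed point}\label{SubFixed}
For a complex sequence $a=(a_p)$, put $D_a(s)=\sum_pa_pp^{-s}$, and let $\|a\|_1$ and $\|a\|_2$ be the $\ell^1$ and $\ell^2$ norms of $(a_pp^{-1/2+\alpha})$. For $\|a\|_2<1/4$ define
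$$R(a)(s)=\sum_p\Big(-\log\big(1-a_pp^{-s}-a_pp^{-(d-1)s}+p^{-ds}\big)-a_pp^{-s}\Big).$$
In the strip we have $R(a)(s)\ll\|a\|_2^2+2^{-d/3}$, with a constant independent of $\eta$. Thus $R$ is a bounded holomorphic map into the bounded functions of $\cB$ with the supremum norm. Its derivative is therefore bounded on $\|a\|_2\leq1/8$.

Let $H$ be continuous on $1/2+\eta/2\leq\sigma\leq1/2+\alpha$ and holomorphic inside, with $\|H\|_*:=\sup|H(s)|(1+|\tau|)^2<\infty$. Integrating over any vertical line in this region, we define
\begin{equation}\label{Defb}
b_p(H)=\frac{\log p}{2\pi i}\int H(w)p^{w-1}dw\ll\|H\|_*\,p^{-1/2+\eta/2}\log p.
\end{equation}
In particular $\|b(H)\|_2\ll\|H\|_*$. For $1/2-\alpha\leq\sigma<1/2+\alpha$ we define
\begin{equation}\label{DefK}
\cK H(s)=\frac1{2\pi i}\int_{(1/2+\alpha)}H(w)P(s+1-w)\,dw.
\end{equation}
If $\sigma>1/2+\eta/2$, moving the line across the pole at $w=s$ gives
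\begin{equation}\label{KeyId}
\cK H(s)+H(s)=\frac1{2\pi i}\int_{(1/2+\eta/2)}H(w)P(s+1-w)\,dw=D_{b(H)}(s),
\end{equation}
and this extends $\cK H$ to the closed strip. Using Lemma \ref{LemP} in \eqref{DefK} when $\sigma\leq1/2+3\eta/4$, and \eqref{KeyId} otherwise, we find that
\begin{equation}\label{BoundK}
\cK H(s)\ll\|H\|_*\,\cL(s)^\kappa.
\end{equation}

If $\|G\|\leq1$ and $\sigma\geq1/2+\eta/2$, then $|\Theta_G(s)|\leq q^{-\eta/3}(|\tau|+3)^{-20}$ by \eqref{Stirling}, since $d\eta$ is large. We may therefore put $H_G=\log(1+\Theta_G)$ and
$$\Psi_c(G)=\cK H_G+D_c+R\big(b(H_G)+c\big).$$

\begin{lem}\label{LemFixed}
Let $\alpha\in\{\eta,2\eta\}$, and let $c$ be a complex sequence with $\|c\|_1<\ep_0$. Then $\Psi_c$ is a contraction of ratio $1/2$ of the closed unit ball of $\cB$. Its fixed point $G_c$ is holomorphic in $c$, and satisfies $\|G_c\|\leq1/4$ and $G_c(s)\ll\cL(s)^\kappa$. The derivative $\dot G$ of $G_c$ in a direction $\dot c$ satisfies
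\begin{equation}\label{Response}
\dot G(s)=D_{\dot c}(s)+O\big((\|D_{\dot c}\|_0+\|\dot c\|_2)\,\cL(s)^\kappa\big).
\end{equation}
\end{lem}

\begin{proof}
We have $\|H_G\|_*\ll q^{-\eta/3}$. As $\ep_0$ is small and $d$ and $q$ are large, the bounds above give $\|\Psi_c(G)\|\leq1/4$ and $\Psi_c(G)(s)\ll\cL(s)^\kappa$. The derivative of $H_G$ in a direction $V$ is
$$\frac{\Theta_G(s)}{1+\Theta_G(s)}\big(V(1-s)-V(s)\big),$$
and its norm $\|\cdot\|_*$ is $O(q^{-\eta/3}\|V\|_0)$. Hence the derivative of $\Psi_c(G)$ in the direction $V$ is at most $\frac14\|V\|_0\cL(s)^\kappa$ at each point $s$. This proves the contraction property. The iterates of $\Psi_c$ at $0$ are holomorphic in $c$ and converge uniformly, so $G_c$ is holomorphic. Differentiating $G_c=\Psi_c(G_c)$ gives
$$|\dot G(s)-D_{\dot c}(s)|\leq\tfrac14\|\dot G\|_0\,\cL(s)^\kappa+O(\|\dot c\|_2).$$
This implies first that $\|\dot G\|_0\ll\|D_{\dot c}\|_0+\|\dot c\|_2$, and then \eqref{Response}.
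\end{proof}

We write $\gamma_n(c)=\gamma_n(G_c)$, and $\partial_p$ for $\partial/\partial c_p$. If $c\in\cC$, then $\|c\|_1\leq\ep_0/2$ for both values of $\alpha$, and the fixed point for $2\eta$ restricts to the fixed point for $\eta$. So in this case $G_c$ extends to $|\sigma-1/2|\leq2\eta$, where $|G_c|\leq\cL/4$.

\begin{proof}[Proof of Proposition \ref{ProConstr}]
Let $G=G_c$ and $a=b(H_G)+c$. Since $c$ is real, $G$ is real on the real axis and $a$ is real. By \eqref{Defb} we have $|a_p|\leq p^{-1/2+\eta}$, and the product \eqref{Euler} converges absolutely and has no zeros for $\sigma>1/2+\eta/2$. A root of $1-a_pz-a_pz^{d-1}+z^d$ satisfies $z^{d-1}(z-a_p)/(1-a_pz)=-1$. The left side is a Blaschke product, so $|z|=1$.

By \eqref{KeyId} and the fixed point equation, for $1/2+\eta/2<\sigma<1/2+\eta$ we have
$$G+H_G=D_a+R(a)=\log F.$$
Thus $F=e^G(1+\Theta_G)$. This is \eqref{Shape}, and it continues $F$ to $\sigma>1/2-\eta$. It also shows that $q^{s/2}\Gamma_{\mathbb R}(s)^dF(s)$ is invariant under $s\mapsto1-s$ in the strip, and so is entire. Its order is one, since $F$ grows at most polynomially in $\sigma\geq1/2$. The remaining assertions follow from Lemma \ref{LemZeros} and \eqref{Phase}.
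\end{proof}

\subsection{Mean values and the explicit formula}

\begin{lem}\label{LemFlat}
Let $c\in\cC$, let $T$ be large, and put $Y=(\log T)^{110}$ and
$$G^\flat(s)=\sum_pb_p(H_G)e^{-p/Y}p^{-s}+D_c(s)+R(a)(s)=:\sum_{n\geq2}g(n)n^{-s}.$$
Then $\sum_n|g(n)|n^{-1/2+\eta/4}\ll(\log T)^{1/10}$. Moreover $G(s)=G^\flat(s)+O((\log T)^{-10})$ for $|\sigma-1/2|\leq\eta/2$ and $T/3\leq\tau\leq4T$.
\end{lem}

\begin{proof}
By \eqref{Defb} the first sum is $O(Y^\eta)$. For the second claim, insert \eqref{Approx} in \eqref{DefK}. The term with $\Gamma(w-s)$ contributes $O(Y^{2\eta}T^{-2})$, and the error term contributes $O(Y^{-1/10}\log T)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LemBasic}]
For $r_n=-1/\rho_n$, the estimates \eqref{Sums} follow from $\gamma_n\sim2\pi n/(d\log n)$. In the other case, let $j\in\{1,2\}$ and write $e^{-jG^\flat(s)/2}=\sum_nv(n)n^{-s}$. By Lemma \ref{LemFlat} we have $\sum_n|v(n)|n^{-1/2+\eta/4}=T^{o(1)}$, so the terms with $n>\sqrt T$ contribute $o(1)$ on the critical line. The sum $\sum_n|v(n)|^2/n$ is an Euler product whose factors are $1+O(p^{-3/2})$. As $Y\to\infty$ it tends to
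$$\mathcal M_j=\prod_p\int_0^1\prod_{l=1}^d\big|1-\alpha_l(p)p^{-1/2}e^{2\pi i\theta}\big|^jd\theta\asymp1.$$
The mean value theorem for Dirichlet polynomials now gives
\begin{equation}\label{Mean}
\int_T^{T'}\big|e^{-G(1/2+i\tau)}\big|^jd\tau=(T'-T)\mathcal M_j+o(T),
\end{equation}
uniformly for $T\leq T'\leq3T$ and $c\in\cC$. We have $\gamma_{n+1}-\gamma_n\sim\pi/\phi'(\gamma_n)$, and $G$ varies by $o(1)$ between $\rho_n$ and $\rho_{n+1}$ because $G'\ll\cL^\kappa$. Hence
$$\sum_{\gamma_n\leq T}|F'(\rho_n)|^{-1}\sim\frac{\mathcal M_1T}{2\pi}=\frac{B_FT}2,\qquad\sum_{N<n\leq2N}\big|e^{-G(\rho_n)}\big|^2\ll N,$$
and \eqref{Sums} follows.

To prove \eqref{Explicit}, put $x=e^t$ and let $\phi(T)=\pi N$, so that $T\asymp x^2/\log x$. We apply Perron's formula to $-F'/F$ or $1/F$ on the line $\sigma=2$, truncated at height $T$, and move to $\sigma=1/2-\eta/2$. On this line $|\Theta_G|\geq(|\tau|+3)^{20}$, so both functions are $O(\cL)$ and the integral is $o(\sqrt x)$. Since $\Theta_G(1/2\pm iT)=1$, it follows from \eqref{Phase} that $|1+\Theta_G|\gg1+|\Theta_G|$ on the horizontal sides for $\sigma\leq1/2+3\eta/4$. Beyond this point the series converge absolutely. The horizontal sides and the truncation therefore contribute $x^{o(1)}$, and the residues give \eqref{Explicit}.
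\end{proof}

\section{Moving finitely many zeros: Proof of Theorem \ref{ThmELI}}\label{SecELI}

The explicit formula forces certain linear combinations of the zeros to be almost stationary as $c$ varies. We show that first and second derivatives together detect every linear form.

\begin{lem}\label{LemCurv}
There is a constant $C_1=C_1(d,q)$ with the following property. Let $\ell\in\mathbb Z^m$ be non-zero, and put $|\ell|=\sum_n|\ell_n|$ and $f(c)=\sum_n\ell_n\gamma_n(c)/|\ell|$. For every $c\in\cC$ there are primes $p,p'\leq(2m)^{C_1}$ such that
$$|\partial_pf(c)|+|\partial_p\partial_{p'}f(c)|\geq(2m)^{-C_1}.$$
\end{lem}

\begin{proof}
In this proof $C$ denotes constants, not always the same, that are independent of $\omega$, $\eta$, $d$ and $q$. Put $\ell_n=0$ for $n>m$, and choose $j\leq m$ to maximise $j^3|\ell_j-\ell_{j+1}|$. Since $|\ell_n|\leq\sum_{h\geq n}|\ell_h-\ell_{h+1}|$, we have $|\ell|\leq Cj^3|\ell_j-\ell_{j+1}|$.

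Let $\lambda=\lambda(\rho_j)$, and let $k$ be an even integer with $\omega\lambda/20\leq k\leq\omega\lambda/10$. By the order in which our constants were chosen, each of $j$, $\gamma_j+1$, $e^{\eta\lambda}$, and any constant depending only on $\omega$, $\eta$ and $d$, is at most $2^k$.

\emph{Step 1: a polynomial model.} Put $x_h=(\gamma_{j+h-1}-\gamma_j)/\omega$ for $1\leq h\leq k$. By \eqref{Phase}, these points lie in $[0,1]$ and are at least $1/(4k)$ apart. Let $\Pi(x)=\prod_h(x-x_h)$. For $z\in\mathbb C^{k/2}$ let $E_z(x)=\sum_{0\leq\mu<k/2}z_\mu x^\mu$ and $|z|=\max_\mu|z_\mu|$. Outside the discs $|x-x_h|<1/(10k)$ we have $|\Pi(x)|\geq C^{-k}(1+|x|)^k$, and hence
\begin{equation}\label{Ratio}
|E_z(x)/\Pi(x)|\leq C^k|z|(1+|x|)^{-k/2}.
\end{equation}
From now on $|z|\leq r:=C_0^{-k}$, where $C_0$ is large and independent of $\omega$, $\eta$, $d$ and $q$. Then $\Pi+E_z$ has exactly one root $x_h(z)$ in the $h$-th disc. Integrating over its boundary gives
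$$x_h(z)=x_h-\frac1{2\pi i}\oint\log\Big(1+\frac{E_z}\Pi\Big)dx,\qquad\frac{\partial^2x_h}{\partial z_\mu\partial z_\nu}(0)=\operatorname*{Res}_{x=x_h}\frac{x^{\mu+\nu}}{\Pi(x)^2}.$$
Let $g(x)=\log\frac{x-x_1}{x-x_2}$, expanded in powers of $1/x$, and let $S$ be the polynomial part of $\Pi g$. Then
$$Q:=\Pi^2(g-S/\Pi)'=\Pi^2g'-S'\Pi+S\Pi'$$
is a polynomial with coefficients of size at most $C^k$. Its degree is at most $k-2$, since $g-S/\Pi=O(|x|^{-k-1})$ at infinity. The residues of $Q/\Pi^2$ are those of $g'$, namely $1$ at $x_1$, $-1$ at $x_2$, and $0$ elsewhere. Thus $\sum_h\ell_{j+h-1}\operatorname{Res}_{x_h}(Q/\Pi^2)=\ell_j-\ell_{j+1}$, and for some $\mu,\nu<k/2$ we have
\begin{equation}\label{Hess}
\Big|\sum_{h\leq k}\ell_{j+h-1}\frac{\partial^2x_h}{\partial z_\mu\partial z_\nu}(0)\Big|\geq C^{-k}|\ell|.
\end{equation}

\emph{Step 2: inserting the model in $F$.} Write $G=G_c$ and $\Theta=\Theta_G$, and define
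$$u(s)=\frac{E_z}\Pi\Big(\frac{s-\rho_j}{i\omega}\Big),\qquad1+U(s)=(1+u(s))(1+u(1-s)).$$
The poles of $U$ are simple and are zeros of $1+\Theta$. The discs of Step 1 correspond to discs about these zeros which lie in $|\sigma-1/2|<\eta/2$. Put $y=\big||\tau|-\gamma_j\big|$. Outside these discs, \eqref{Ratio} gives $|U(s)|\leq C^kr(1+y)^{-k/2}$. On the line $\sigma=11/20$ we also have $|x|\geq1/(20\omega)$ in \eqref{Ratio}. Since $1+|\tau|\leq(1+\gamma_j)(1+y)$, we get
\begin{equation}\label{Far}
|U(\tfrac{11}{20}+i\tau)|\leq C^k\omega^{k/4}(1+|\tau|)^{-2}.
\end{equation}
For $|\sigma-1/2|\leq2\eta$, \eqref{Stirling} gives $|\Theta(s)|\leq e^{4\eta\lambda(s)}\leq C^k(1+y)^{k/4}$. So if $C_0$ is large enough, then $|(1+\Theta)U|\leq2^{-k}(1+|\tau|)^{-2}$ in this whole strip, where inside the discs we use the maximum principle. Hence
$$V=\log\big(1+\tfrac12(1+\Theta)U\big)$$
is holomorphic in this strip and obeys the same bound. In particular $\|G+V\|\leq1/2$. Since $U(1-s)=U(s)$ and $\Theta(1-s)=1/\Theta(s)$, we have
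\begin{equation}\label{Surgery}
1+\Theta_{G+V}(s)=e^{-V(s)}\big(e^{V(s)}+\Theta(s)e^{V(1-s)}\big)=e^{-V(s)}(1+\Theta(s))(1+U(s)).
\end{equation}
By Lemma \ref{LemZeros} and continuity in $z$, it follows that $\gamma_{j+h-1}(G+V)=\gamma_j+\omega x_h(z)$ for $1\leq h\leq k$, and that $\gamma_n(G+V)=\gamma_n$ for all other $n$.

\emph{Step 3: restoring the Euler product.} Moving the line in \eqref{Defb} to $\re w=1/2-2\eta$ gives $b_p(V)\ll2^{-k}p^{-1/2-2\eta}\log p$. Thus $\|b(V)\|_1\ll2^{-k}$, and \eqref{KeyId} continues to the identity $\cK V=D_{b(V)}-V$ on $|\sigma-1/2|\leq\eta$. Put $H=\log(1+U)$, which is holomorphic for $\sigma\geq1/2+\eta/2$. By \eqref{Surgery} we have $H_{G+V}=H_G+H-V$. With $a=b(H_G)+c$, we obtain
$$\Psi_{c+b(V)}(G+V)-(G+V)=\cK H+R(a+b(H))-R(a).$$
In the integrals defining $\cK H$ and $b(H)$ we move the line to $\re w=11/20$. By Lemma \ref{LemP} and \eqref{Far}, both $\|\cK H\|$ and $\|b(H)\|_2$ are at most $C^k\omega^{k/4}$.

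Let $Y=\omega^{-k/\eta}$. Put $c_p(z)=c_p+b_p(V)$ for $p\leq Y$, and $c_p(z)=c_p$ otherwise. The omitted part of $b(V)$ has norm $\|\cdot\|_1\ll Y^{-\eta}=\omega^k$. Since $\Psi_{c(z)}$ is a contraction, we conclude that $\|G_{c(z)}-(G+V)\|\leq C^k\omega^{k/4}$. By \eqref{Gram} and Cauchy's estimate, each $\gamma_n(\cdot)$ is $1$-Lipschitz on the ball of radius $1/2$ in $\cB$. Therefore
$$\Big|f(c(z))-f(c)-\frac\omega{|\ell|}\sum_{h\leq k}\ell_{j+h-1}\big(x_h(z)-x_h\big)\Big|\leq C^k\omega^{k/4}\qquad(|z|\leq r).$$
The expression inside the absolute value is holomorphic in $z$, so its second derivatives at $0$ are at most $2r^{-2}C^k\omega^{k/4}$. Recall that $\omega\geq2^{-k}$. We fix $\omega$ so small that these derivatives are negligible compared with the contribution of \eqref{Hess}. Then some second derivative of $f(c(z))$ at $0$ has size at least $C^{-k}$.

Finally, $c(0)=c$ and $|c_p(z)-c_p|\leq1$, so the first and second derivatives of $c_p(z)$ at $0$ are at most $C^k$. The chain rule gives primes $p,p'\leq Y$ with $|\partial_pf(c)|+|\partial_p\partial_{p'}f(c)|\geq C^{-k}Y^{-2}$. As $k\ll_{d,q}\log(2m)$, the lemma follows.
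\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmELI}]
Suppose that $g''=O(1)$ on an interval of length at most $1$, and that $0<\mu\leq1$. Cutting the interval into pieces whose length is a small multiple of $\mu$, we see that
\begin{equation}\label{Sub}
\operatorname{meas}\{|g|\leq\delta,\ |g'|\geq\mu\}\ll\delta/\mu^2.
\end{equation}
Let $f$ be as in Lemma \ref{LemCurv}, with $\ell_m\neq0$. By \eqref{Gram} and Cauchy's estimate, its partial derivatives of orders $1$, $2$ and $3$ are $O(1)$ on $\cC$. The $c_p$ are independent, and $c_p$ has a density which is $O(p^2)$. Put $\mu=\frac12(2m)^{-C_1}$, and suppose that $\delta^{1/3}\leq\mu$. At every $c\in\cC$ there are $p,p'\leq(2m)^{C_1}$ such that either $|\partial_pf|\geq\delta^{1/3}$, or $|\partial_pf|\leq\delta^{1/3}$ and $|\partial_{p'}\partial_pf|\geq\mu$. We apply \eqref{Sub} to $f-y$ in the variable $c_p$ in the first case, and to $\partial_pf$ in the variable $c_{p'}$ in the second. This gives
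$$\pr(|f-y|\leq\delta)\ll(2m)^{6C_1}\delta^{1/3}$$
for every real $y$, and for larger $\delta$ this bound is trivial. In particular the law of $f$ has no atoms. Since $\htt(\ell)\geq2m$, the choice $y=0$ and $\delta=\htt(\ell)^{-18C_1-6}$ gives a probability $O(\htt(\ell)^{-2})$. Moreover $\sum_\ell\htt(\ell)^{-2}=\prod_n(1+O(n^{-2}))<\infty$. The Borel--Cantelli lemma completes the proof.
\end{proof}

\section{The contribution of the largest zeros: Proof of Proposition \ref{ProSmall}}

Put $L=\log N$ and $T=g_N$, so that $T\asymp N/L$. Let $W$ be a smooth function with bounded derivatives, supported in $[\gamma_N,\gamma_{2N}]$ and equal to $1$ on $[\gamma_N+1,\gamma_{2N}-1]$. Inserting the weight $W(\gamma_n)$ in $S_N(t)$ affects $O(L)$ terms, each of size $T^{-1+o(1)}$. By \eqref{Amp} and Poisson summation in the variable $\phi(\tau)/\pi+1/2$, we get
$$S_N(t)=\frac1\pi\sum_{k\in\mathbb Z}(-1)^kI_k+O(T^{-1/2}),\qquad I_k=\int\frac{W(\tau)\cA(\tau)}{1/2+i\tau}e^{i(t\tau-2k\phi(\tau))}d\tau.$$
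On the support of $W$ we have $\phi'\asymp L$. By Cauchy's estimate we also have $\phi^{(j)}\ll_jL^\kappa$ for $j\geq2$, and $\cA^{(j)}\ll_jL^{j\kappa}|\cA|$. By \eqref{Mean}, the integral of $|\cA|$ over this support is $O(TL)$.

Suppose first that $k=0$ or $|k|>L^{3/5}$. Since $L/3\leq t\leq L^{3/2}$, we have $|t-2k\phi'|\gg(1+|k|)L$. Ten integrations by parts give $I_k\ll L\big((1+|k|)L^{1-\kappa}\big)^{-10}$. These terms contribute $O(L^{-8})$.

Now let $0<|k|\leq L^{3/5}$. In the definitions of $\cA$ and $\phi$ we replace $G$ by the function $G^\flat$ of Lemma \ref{LemFlat}. This changes $I_k$ by $O(|k|L^{-9})$, which is acceptable. On the critical line, $G^\flat$ and its derivative are trigonometric series whose coefficients have absolute sum $O(L^{1/10})$. We expand $\cA$ and $\exp(-2ik\im G^\flat)$ in such series. This writes the new integral as a linear combination of the integrals
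$$\int\frac{W(\tau)\phi_0'(\tau)^j}{1/2+i\tau}e^{i(y\tau-2k\phi_0(\tau))}d\tau,\qquad y\in\mathbb R,\ j\in\{0,1\},$$
with coefficients of absolute sum $\exp(O(L^{7/10}))=T^{o(1)}$. Here $\phi_0''\gg1/T$, and the amplitude has total variation $O(L/T)$. By the second derivative test \cite[Lemma 4.4]{Ti}, each integral is $O(LT^{-1/2})$, uniformly in $y$. Summing over $k$ completes the proof. \qed

\section{The contribution of the intermediate zeros: Proof of Proposition \ref{ProLarge}}

In this section constants may depend on $\ep$. Let $N$ be a large power of two, $L=\log N$ and $T=g_N$. We shall prove that there is a constant $C$ such that
\begin{equation}\label{Goal}
\pr\Big(\max_{X\leq t\leq2X}|S_N(t)|>CL^{-3}\Big)\ll X^{-4}\qquad\text{for }L^{3/2}\leq X\leq\exp(N^{1-\ep}).
\end{equation}
Summing over $X=2^jL^{3/2}$ gives $O(L^{-6})$, which is summable over powers of two $N$. So the proposition follows from \eqref{Goal} and the Borel--Cantelli lemma.

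Put
$$\Delta=X/L,\qquad Y=\min(\Delta^{1/100},N^{100}),\qquad B=10^6/\ep,$$
and let $Z$ be the largest power of two not exceeding $\min(N,Y^B)$. Then
\begin{equation}\label{Sizes}
\Delta\geq X^{1/3},\quad Y\geq L^{1/200},\quad L^\kappa\leq Y^{1/100},\quad Y\leq(2Z)^{100},\quad Z^\ep\geq L^{1000}.
\end{equation}
We divide $(N,2N]$ into \emph{blocks} of $Z$ consecutive integers. By \eqref{Phase}, the ordinates attached to one block differ by at most $Z$.

\subsection{Moving one zero}
Fix a smooth function $W\geq0$, supported in $[1/2,1]$, such that $\widetilde W(z)=\int W(x)x^{-z-1}dx$ satisfies $\widetilde W(0)=1$. Put
$$Q(z)=\sum_p\frac{\log p}{p^{1+z}}W\Big(\frac pY\Big).$$
By Mellin inversion and Lemma \ref{LemP}, for $|\re z|\leq\eta$ we have
\begin{equation}\label{Qest}
Q(z)=Y^{-z}\widetilde W(z)+O\big(Y^{-1/10}\cL(z)\big),
\end{equation}
and $\widetilde W(z)\ll_j(1+|z|)^{-j}$ for every $j$.

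Put $Y_0=\min(Y,T/3)$. We call a block $I$ \emph{good} if $|Q(z)|\leq Y^{-1/15}$ whenever $|\re z|\leq\eta$ and $\im z$ lies within $Y_0+2$ of $g_n$ or of $g_n+g_{n'}$, for some $n,n'\in I$. This notion does not depend on $c$.

\begin{lem}\label{LemGood}
The blocks that are not good contain $O(NL^{-10})$ integers in total.
\end{lem}

\begin{proof}
All the relevant heights lie in $[T/2,7T]$. If $Y\geq L^{40}$, every block is good by \eqref{Qest}. Suppose that $Y<L^{40}$. For fixed $j$ and $|\sigma|\leq2\eta$, the mean value theorem applied to $Q^j$ gives $\int_0^{8T}|Q(\sigma+i\tau)|^{2j}d\tau\ll_jTY^{-j/2}$. By subharmonicity, the heights at which the required bound fails are covered by $O_j(TY^{-j/3})$ unit intervals. Each of these affects blocks containing $O((Y+Z)L)=O(Y^{B+200})$ integers. Taking $j$ large proves the lemma.
\end{proof}

\begin{lem}\label{LemMove}
Let $c\in\cC$, let $I$ be a good block, and let $n_1,\dots,n_{2k}\in I$ with $k\leq Y^{1/20}$. Suppose that one of $\gamma_{n_1},\dots,\gamma_{n_{2k}}$ is \emph{isolated}, meaning that it is at distance at least $Y^{\ep/1000}$ from the other $2k-1$. Then, for any choice of signs, there is a prime $p\leq Y$ with
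$$\big|\partial_p(\pm\gamma_{n_1}\pm\cdots\pm\gamma_{n_{2k}})(c)\big|\geq\frac1{LY}.$$
\end{lem}

\begin{proof}
Let $\gamma$ be the isolated ordinate. We differentiate in the direction
$$\dot c_p=\frac{\log p}{\sqrt p}W\Big(\frac pY\Big)\sin(\gamma\log p),\qquad D_{\dot c}(s)=\frac{Q(s-\frac12-i\gamma)-Q(s-\frac12+i\gamma)}{2i}.$$
Since $I$ is good, $|D_{\dot c}(s)|\leq Y^{-1/15}$ for $|\tau|\leq Y_0$. For larger $|\tau|$ we use $D_{\dot c}\ll Y^\eta$ and $Y_0^{-10}\ll Y^{-1/11}$. Thus $\|D_{\dot c}\|_0\ll Y^{-1/15}$, and clearly $\|\dot c\|_2\ll Y^{-1/3}$. By \eqref{Response} and \eqref{Sizes} we get $\dot G(\rho_n)=D_{\dot c}(\rho_n)+O(Y^{-1/18})$ for $n\in I$. Differentiating the equation $\phi(\gamma_n)=\pi(n-1/2)$, and using again that $I$ is good, we obtain
$$2\phi'(\gamma_n)\dot\gamma_n=-2\im\dot G(\rho_n)=\re Q\big(i(\gamma_n-\gamma)\big)+O(Y^{-1/18}).$$
Here $|\gamma_n-\gamma|\leq Z\leq Y^B$. By \eqref{Qest}, the right side is $1+O(Y^{-1/18})$ for the isolated ordinate, and $O(Y^{-1/18})$ for each of the others. So the derivative of our signed sum in the direction $\dot c$ is $\gg1/L$ in absolute value. Since $\sum_p|\dot c_p|\ll\sqrt Y$, the lemma follows.
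\end{proof}

\subsection{Linearisation}
Put
$$K=\frac{4(B+17)}\ep,\qquad k=\Big\lceil\frac{K\log X}{\log Z}\Big\rceil,\qquad J=\lceil20(K+B)\rceil,\qquad m=\lceil\Delta^{3/4}\rceil.$$
If $Y=\Delta^{1/100}$, then $k=O(1)$ by \eqref{Sizes}. Otherwise $Y=N^{100}$, $Z=N$ and $k\leq N^{1-\ep}$. In both cases
\begin{equation}\label{Sizek}
k\leq\min(Y^{1/20},Z^{1-\ep}),\qquad X^K\leq Z^k\leq X^{K+B}\leq\Delta^{J/5}.
\end{equation}

Divide $[-1,1]$ into $m$ equal intervals. For $p\leq Y$ and $j\leq J$ we condition on the interval that contains the variable $\xi_{p,j}$ of \eqref{Measure}, and we condition on the values of all the other $\xi_{p,j}$. It suffices to prove \eqref{Goal} for this conditional probability. We now have $c=c^0+z/m$, where $c^0\in\cC$ is fixed, $z_p=0$ for $p>Y$, and
$$z_p=\ep_0p^{-2}\sum_{j\leq J}2^{-j}\xi'_{p,j}\qquad(p\leq Y),$$
with the $\xi'_{p,j}$ independent and uniform on $[-1,1]$. In particular $|z_p|\leq1$, and
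\begin{equation}\label{Char}
\mathbb E\big(e^{iyz_p}\big)\ll(Y^2/|y|)^J.
\end{equation}

Let $X\leq t\leq2X$ and $N<n\leq2N$, and put $l_n(z)=m^{-1}\sum_{p\leq Y}z_p\,\partial_p\gamma_n(c^0)$. For a moment we allow complex $z_p$ with $|z_p|\leq Y$ for $p\leq Y$, so that $\|z/m\|_1\leq\Delta^{-2/3}$. On the complex ball $\|c\|_1<\ep_0$, Lemma \ref{LemFixed} and \eqref{Gram} show that $\gamma_n(c)-g_n\ll L^{\kappa-1}$ and $G_c(\rho_n(c))\ll L^\kappa$. Cauchy's estimate gives
$$t\big(\gamma_n(c^0+z/m)-\gamma_n(c^0)-l_n(z)\big)\ll\Delta^{-1/3}L^\kappa\ll1.$$
It also shows that $G_c(\rho_n(c))$ changes by $O(1)$. Hence, by \eqref{Phase}, the holomorphic extension of $r_n$ given by \eqref{Amp} satisfies
\begin{equation}\label{Compare}
|r_n(c^0+z/m)|\asymp|r_n(c^0)|.
\end{equation}
Expanding in a Taylor series on this polydisc, we obtain
\begin{equation}\label{Taylor}
r_n(c)e^{it\gamma_n(c)}=e^{itl_n(z)}\sum_\nu w_{n,\nu}(t)z^\nu,\qquad w_{n,\nu}(t)\ll|r_n(c^0)|\,Y^{-|\nu|},
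\end{equation}
where $\nu$ runs over multi-indices. Note that $\sum_\nu Y^{-|\nu|}\leq(1-1/Y)^{-Y}\ll1$.

We discard the $n$ with $|r_n(c^0)|>L^6/N$, and then the blocks that are not good. By \eqref{Sums}, \eqref{Compare} and Lemma \ref{LemGood}, the discarded terms contribute $O(L^{-4})$ to $S_N(t)$, for all $t$. For a good block $I$, let $S_I(t)$ be the sum of $r_ne^{i\gamma_nt}$ over the remaining $n\in I$. Trivially $S_I(t)\ll L^6Z/N$.

\subsection{Large moments}
Let $I$ be a good block, and let $w_n$ be fixed numbers with $|w_n|\leq1$. We claim that
\begin{equation}\label{Moment}
\mathbb E\Big|\sum_{n\in I}w_ne^{itl_n(z)}\Big|^{2k}\leq2Z^{2k-\ep k/2}.
\end{equation}
Expand the left side as a sum over $(n_1,\dots,n_{2k})\in I^{2k}$. Suppose that the tuple has an isolated ordinate at $c^0$. By Lemma \ref{LemMove}, some $z_p$ occurs in the phase with a coefficient of size at least $\Delta/(Ym)\gg\Delta^{6/25}$. By independence, \eqref{Char} and \eqref{Sizek}, the expectation of this term is at most $\Delta^{-J/5}\leq Z^{-k}$ in absolute value.

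To count the other tuples, join two of the $2k$ positions when their ordinates are less than $Y^{\ep/1000}$ apart. This graph has no isolated vertex. Colouring a spanning forest with two colours, we find a set of $k$ positions such that every other position is adjacent to one of them. A unit interval contains $O(L)$ of our ordinates, so the number of these tuples is at most
$$4^kZ^k\big(O(kY^{\ep/1000}L)\big)^k\leq Z^{2k-\ep k/2},$$
by \eqref{Sizes} and \eqref{Sizek}. This proves \eqref{Moment}.

By \eqref{Taylor}, \eqref{Moment} and Minkowski's inequality, we have
$$\big(\mathbb E|S_I(t)|^{2k}\big)^{1/(2k)}\ll L^6Z^{-\ep/4}\,\frac ZN.$$
Hence, by Markov's inequality, \eqref{Sizes} and \eqref{Sizek},
$$\pr\Big(|S_I(t)|>L^{-3}\frac ZN\Big)\leq\big(O(L^9Z^{-\ep/4})\big)^{2k}\leq Z^{-\ep k/4}\leq X^{-B-17}.$$
The ordinates in $I$ differ by at most $Z$, so $|S_I(t)|$ is Lipschitz in $t$ with constant $O(L^6Z^2/N)$. We apply the last bound at $O(XZL^9)=O(X^{B+7})$ points of $[X,2X]$, spaced $1/(ZL^9)$ apart. It follows that
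\begin{equation}\label{BlockBound}
\max_{X\leq t\leq2X}|S_I(t)|\ll L^{-3}\frac ZN,
\end{equation}
except with probability $O(X^{-10})$.

By Markov's inequality once more, with probability $1-O(X^{-4})$ the bound \eqref{BlockBound} fails for at most $X^{-6}N/Z\leq L^{-9}N/Z$ good blocks. By the trivial bound these contribute $O(L^{-3})$ to $S_N(t)$, and by \eqref{BlockBound} so do the others. This proves \eqref{Goal}, and completes the proof of Proposition \ref{ProLarge}. \qed

\begin{thebibliography}{99}

\bibitem{BoRo} I. Bochkov and R. Romanov, \emph{On zeroes and poles of Helson zeta functions}, arXiv:2106.15949.

\bibitem{BoJe} H. Bohr and B. Jessen, \emph{One more proof of Kronecker's theorem}, J. London Math. Soc. 7 (1932).

\bibitem{GoSu} D. A. Goldston and A. I. Suriajaya, \emph{The prime number theorem and pair correlation of zeros of the Riemann zeta-function}, arXiv:2205.06503.

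\bibitem{Go} S. M. Gonek, \emph{Finite Euler products and the Riemann hypothesis}, Trans. Amer. Math. Soc. 364 (2012).

\bibitem{HB} D. R. Heath-Brown, \emph{Gaps between primes, and the pair correlation of zeros of the zeta-function}, Acta Arith. 41 (1982).

\bibitem{In} A. E. Ingham, \emph{On two conjectures in the theory of numbers}, Amer. J. Math. 64 (1942).

\bibitem{KlMa} D. Y. Kleinbock and G. A. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. 148 (1998).

\bibitem{KNS} A. Kulikov, F. Nazarov and M. Sodin, \emph{Fourier uniqueness and non-uniqueness pairs}, arXiv:2306.14013.

\bibitem{La} Y. Lamzouri, \emph{An effective Linear Independence conjecture for the zeros of the Riemann zeta function and applications}, arXiv:2311.04860.

\bibitem{Mo} H. L. Montgomery, \emph{The zeta function and prime numbers}, Proceedings of the Queen's Number Theory Conference 1979, Queen's Papers in Pure and Appl. Math. 54 (1980).

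\bibitem{MoVa} H. L. Montgomery and R. C. Vaughan, \emph{Multiplicative number theory I. Classical theory}, Cambridge University Press, 2007.

\bibitem{Ng} N. Ng, \emph{Prime number error terms}, arXiv:2505.11295.

\bibitem{Op} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint, 30 September 2026, github.com/openai/math.

\bibitem{Se} K. Seip, \emph{Universality and distribution of zeros and poles of some zeta functions}, arXiv:1812.11729.

\bibitem{So} K. Soundararajan, \emph{Partial sums of the M\"obius function}, J. Reine Angew. Math. 631 (2009).

\bibitem{Ti} E. C. Titchmarsh, \emph{The theory of the Riemann zeta-function}, 2nd ed., Oxford University Press, 1986.

\bibitem{Wi} A. Wintner, \emph{On the distribution function of the remainder term of the prime number theorem}, Amer. J. Math. 63 (1941).

\end{thebibliography}

\end{document}
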